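# Multiplicative controllability and ergodicity for stochastic parabolic systems with sign-changing states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider linear parabolic systems on the $d$-dimensional torus, with diffusion $(-\Delta)^a$, $a\ge1$, and multiplicative noise, and we study the direction $u/\|u\|$ of their solutions. Hairer and Rosati proved that this direction, taken up to sign, is uniquely ergodic when $a>d/2$ and the noise is sufficiently nondegenerate. This leaves out the Laplacian in dimension $d\ge2$. We prove unique ergodicity for every $a\ge1$ and every $d$, with a noise that may have only finitely many modes. We also count the ergodic measures on the unit sphere: there are two for the scalar heat equation and one in every other case. For noises with algebraically decaying spectrum we obtain a spectral gap in all dimensions, uniformly in the initial state. The method comes from multiplicative controllability: large static controls, which preserve the sign of a state, alternate with pure diffusion, which moves its zero set.

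## 1. Introduction

We investigate the long time behaviour of the system
$$
\begin{cases}du+Lu\,dt=\displaystyle\sum_{j\ge1}B_j(x)\,u\,dW^j&\text{in }\mathbb T^d\times(0,\infty),\\ u(\cdot,0)=u_0 .\end{cases}\tag{1.1}
$$
The state $u$ takes values in $\mathbb R^m$, and $L=\operatorname{diag}(\kappa_1,\dots,\kappa_m)(-\Delta)^a$ with $\kappa_i>0$ and $a\ge1$. The $B_j$ are matrix valued functions, the $W^j$ are independent standard Brownian motions, and integrals are in the Itô sense. The case $m=a=1$ is special, because then nonnegative states stay nonnegative. Our objects are the *angular process* $\pi_t=u(t)/\|u(t)\|_{L^2}$ and the *projective process* $[\pi_t]$, in which $\pi$ and $-\pi$ are identified.

### Equations with multiplicative noise and their applications

System (1.1) arises by linearizing a stochastic reaction-diffusion system at an equilibrium where the noise vanishes. For $m=a=1$ it is linked to the KPZ and Burgers equations by the Cole–Hopf transform. Linear stability is decided by the Lyapunov exponent of (1.1), which is a time average along the projective process. Hence one wants to know whether this process forgets its initial state, and how fast.

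### Structure of the paper

Sections 1.1–1.3 contain the background, the assumptions and the construction of the solution operator. In Section 2 we state Theorems 1 and 2 and two control results, Theorems 3 and 4, and we prove Theorem 1. Theorems 3 and 4 are proved in Sections 3 and 4. Section 5 supplies an energy bound, and Section 6 proves Theorem 2.

### 1.1. Mathematical motivations, state of the art and contents

**State of the art for projective processes.** For $m=a=1$ and positive data, unique ergodicity goes back to Sinai [17]; see also [16]. Hairer and Rosati [7] went beyond this order preserving setting. For all $a\ge1$ they constructed invariant measures and bounded the Lyapunov exponent from below. They obtained uniqueness, a spectral gap and the Furstenberg–Khasminskii formula under stronger assumptions on the noise and the condition $a>d/2$, which their use of the Bismut–Elworthy–Li formula requires. Three questions are left.

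- **(Q1)** Is the projective process uniquely ergodic when $a\le d/2$, or when the noise is degenerate?
- **(Q2)** Is there a spectral gap when $a\le d/2$?
- **(Q3)** Does the angular process have a single invariant measure when $a>1$? This is suggested in [7, Section 2] and left aside.

More recently, unique ergodicity was proved for projective processes driven by the two-dimensional Navier–Stokes equations with nondegenerate additive noise [13, 15]. Those results concern different equations. To our knowledge (Q1)–(Q3) have remained open.

**State of the art for multiplicative controllability.** The basic difficulty in (1.1) is that the noise does not act where $u$ vanishes. The same difficulty is familiar for the control system $u_t+Lu=\alpha(x,t)u$, see [8]. Cannarsa, Floridia and Khapalov [1], and then Floridia, Nitsch and Trombetti [4] for degenerate equations, overcame it in one dimension by alternating two actions. A large static control, applied for a short time, multiplies the state by a positive function and leaves its points of sign change in place. Pure diffusion, started from data prepared in this way, moves those points.

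**Contents of the paper.** We transfer the alternating strategy of [1, 4] to (1.1). Cameron–Martin shifts of the noise provide the static controls, and averaging over the noise provides pure diffusion. We find that the convex cone generated by the reachable states is the whole space, unless $m=a=1$ and $u_0$ has constant sign. We also find that the support of the solution operator contains an operator of rank one. These facts replace the regularity of transition probabilities used in [7]. They answer (Q1) and (Q3) for noises with as few as $2d+m^2$ modes. With a bound on negative moments, they also answer (Q2).

The passage from irreducibility and rank one limits to a simple top exponent follows Guivarc'h and Raugi [6] and Ledrappier [10]. The passage from there to a spectral gap follows Le Page [11]. Proposition 2.1 is a variant of the lower bound of [7] and uses their energy median. We prove it only because our assumptions differ.

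**Some open problems.** Our spectral gap is in a Hölder norm, and we make no claim about total variation. We also do not prove a spectral gap when the noise has finitely many modes. In that case we obtain exponential synchronization only in the almost sure sense.

### 1.2. Problem formulation

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ carry the normalized Lebesgue measure. Let $H=L^2(\mathbb T^d;\mathbb R^m)$, with norm $\|\cdot\|$, and write $\|\cdot\|_{-s}$ for the norm of $H^{-s}$, defined with the Fourier weight $\langle\xi\rangle^{-s}=(1+|\xi|^2)^{-s/2}$. The space of *admissible static controls* is
$$\mathcal N=\Big\{\sum_jc_jB_j:\ c\in\ell^2\Big\}.$$
We always assume the following.

- **(A.1)** $B_j\in C^1(\mathbb T^d;\mathbb R^{m\times m})$ and $\sum_j\|B_j\|_{C^1}^2<\infty$.
- **(A.2)** $\mathcal N$ contains the constant matrices and the functions $\cos x_i\,I$, $\sin x_i\,I$, for $i=1,\dots,d$.

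For the spectral gap we assume in addition:

- **(A.3)** There is $\gamma>d/2+1$ such that $\sum_j\langle B_j,g\rangle^2\asymp\|g\|_{-\gamma}^2$ for all $g\in L^2(\mathbb T^d;\mathbb R^{m\times m})$.

The symbol $\asymp$ means that the ratio of the two sides lies between two positive constants.

**Example 1.1.** All three assumptions hold if the $B_j$ are the elementary matrices multiplied by $\langle\xi\rangle^{-\gamma}\cos(\xi\cdot x)$ and $\langle\xi\rangle^{-\gamma}\sin(\xi\cdot x)$, $\xi\in\mathbb Z^d$.

**Remark 1.1.** Some condition like (A.2) is needed. If no $B_j$ depends on $x_1$, the data $v(x_2,\dots,x_d)$ and $v(x_2,\dots,x_d)\cos x_1$ give solutions that stay orthogonal forever.

### 1.3. Well-posedness

For $u_0\in H$, problem (1.1) has a unique solution in $L^2\big(\Omega;C([0,T];H)\cap L^2(0,T;H^a)\big)$, and Itô's formula holds for $\|u\|^2$ [14]. If $m=a=1$, nonnegative data give nonnegative solutions [9]. Set $\Lambda=\langle L\pi,\pi\rangle$. As long as $u\ne0$,
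$$
d\log\|u\|=\Big[-\Lambda+\sum_j\Big(\tfrac12\|B_j\pi\|^2-\langle B_j\pi,\pi\rangle^2\Big)\Big]dt+\sum_j\langle B_j\pi,\pi\rangle\,dW^j.\tag{1.2}
$$
Let $\mathcal L_2$ be the space of Hilbert–Schmidt operators on $H$, with norm $\|\cdot\|_2$.

**Lemma 1.1.** *For $t>0$ there is a random $S_t\in\mathcal L_2$ such that $u(t)=S_tu_0$ a.s., for every $u_0$. Moreover $\mathbb ES_t=e^{-tL}$, and the Wiener chaos expansion $S_t=\sum_nI_n$ satisfies $\sum_n2^n\,\mathbb E\|I_n\|_2^2<\infty$.*

**Proof.** Iterating Duhamel's formula gives $I_0=e^{-tL}$ and
$$I_n=\sum_{j_1,\dots,j_n}\int_{0<t_1<\dots<t_n<t}e^{-(t-t_n)L}B_{j_n}\cdots B_{j_1}e^{-t_1L}\,dW^{j_1}_{t_1}\cdots dW^{j_n}_{t_n}.$$
One of the $n+1$ time intervals has length at least $t/(n+1)$. With $\sigma^2=\sum_j\|B_j\|_\infty^2$, the Itô isometry yields
$$\mathbb E\|I_n\|_2^2\le\frac{(\sigma^2t)^n}{n!}\,\big\|e^{-tL/(n+1)}\big\|_2^2 .$$
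The last factor grows polynomially in $n$. $\diamond$

Let $S_{s,t}$ be the solution operator from time $s$ to time $t$. It is independent of $S_s$, and $S_t=S_{s,t}S_s$ a.s. Applying the mean square continuity of solutions to the columns of $S_s$, we see that $t\mapsto S_t$ is continuous from $(0,\infty)$ to $L^2(\Omega;\mathcal L_2)$. By Kingman's theorem the limits
$$\lambda_1=\lim_n\tfrac1n\log\|S_n\|,\qquad\lambda_1+\lambda_2=\lim_n\tfrac1n\log\|{\wedge^2}S_n\|$$
exist a.s. in $[-\infty,\infty)$ and equal the limits of the corresponding expectations.

## 2. Main results

We equip the projective space of $H$ with the distance $\delta(u,v)=\|u\wedge v\|/(\|u\|\|v\|)$, the sine of the angle between $u$ and $v$. Theorem 4 will show that nonzero solutions never vanish, so $\pi_t$ is well defined. Below, $u$ and $v$ are solutions driven by the same noise, with deterministic nonzero data $u_0,v_0\in H$.

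**Theorem 1.** *Let $d,m\ge1$ and $a\ge1$, and assume (A.1), (A.2).*

*(a) The exponent $\lambda_1$ is finite and $\lambda_2<\lambda_1$. Almost surely,*
$$\lim_{t\to\infty}\tfrac1t\log\|u(t)\|=\lambda_1,\qquad\limsup_{t\to\infty}\tfrac1t\log\delta(u(t),v(t))\le\lambda_2-\lambda_1 .$$

*(b) The projective process has exactly one invariant probability measure $\nu$. The law of $[\pi_t]$ converges weakly to $\nu$ for every $u_0\neq0$, and*
$$\lambda_1=\int\Big[-\langle L\pi,\pi\rangle+\sum_j\Big(\tfrac12\|B_j\pi\|^2-\langle B_j\pi,\pi\rangle^2\Big)\Big]d\nu .$$

*(c) If $(m,a)\ne(1,1)$, the angular process has exactly one invariant probability measure. If $m=a=1$, it has exactly two ergodic ones, carried by the nonnegative and by the nonpositive functions.*

### Further results

Under (A.3), put $\|\cdot\|_*=\|\cdot\|_{-\gamma-a}$, and let $\delta_*\le1$ be the projective distance associated with this norm.

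**Theorem 2.** *Let $d,m\ge1$ and $a\ge1$, and assume (A.1)–(A.3). There are $\beta,\rho,C>0$ such that, for all nonzero $u_0,v_0\in H$ and all $t\ge1$,*
$$\mathbb E\Big[\delta(u(t),v(t))^\beta+\delta_*(u(t),v(t))^\beta\Big]\le Ce^{-\rho t}\,\delta_*(u_0,v_0)^\beta .$$

Let $\mathcal P_t$ be the Markov semigroup of the projective process. Let $[g]$ and $[g]_*$ be the $\beta$-Hölder seminorms of $g$ for $\delta$ and $\delta_*$.

**Corollary 2.1 (Spectral gap).** *Under the assumptions of Theorem 2, for $t\ge1$,*
$$\Big\|\mathcal P_tg-\int g\,d\nu\Big\|_\infty+[\mathcal P_tg]_*\le Ce^{-\rho t}\min\{[g],[g]_*\}.$$

**Proof.** Theorem 2 bounds $|\mathcal P_tg(u_0)-\mathcal P_tg(v_0)|$, which gives the estimate of the seminorm. For the other term, integrate this bound in $v_0$ against $\nu$. $\diamond$

### 2.1. Control strategy for the proof of Theorem 1

Let $\Sigma_t\subset\mathcal L_2$ be the support of the law of $S_t$. By independence,
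$$\Sigma_s\Sigma_t\subset\Sigma_{s+t}.\tag{2.1}$$
The role of the reachable set is played by $K_t(u)$, the closed convex cone generated by $\{Au:A\in\Sigma_t\}$. A closed convex set contains the expectation of every integrable random vector with values in it. Hence Lemma 1.1 and (2.1) give
$$e^{-tL}u\in K_t(u),\qquad e^{-sL}K_t(u)\subset K_{t+s}(u).\tag{2.2}$$
Thus pure diffusion is always available as a control action. We alternate it with static controls, as in [4].

### 2.2. A control result that preserves the zero set

**Theorem 3.** *Let $t>0$ and $u\in H$.*

*(a) The cone $K_t(u)$ is invariant under multiplication by every bounded measurable scalar function $\psi\ge0$. If $m\ge2$, it is also invariant under every constant matrix.*

*(b) The set $\Sigma_t$ contains an operator of rank one.*

### 2.3. Controllability by means of pure diffusion

**Theorem 4.** *Let $t>0$ and $u\in H\setminus\{0\}$.*

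*(a) For every $\eta\in H\setminus\{0\}$ we have $\mathbb P(\langle S_tu,\eta\rangle=0)=0$.*

*(b) We have $K_t(u)=H$, unless $m=a=1$ and $u$ has constant sign.*

In particular $S_tu\ne0$ a.s. Since zero is absorbing, a.s. the solution is nonzero at all times.

### 2.4. Proof of Theorem 1

We need the following bound, which is proved in Section 5.

**Proposition 2.1.** *If $u_0$ is a nonzero constant, then $\mathbb E\int_0^T\Lambda\,dt\le CT$ for all $T>0$.*

We also use two known results.

**Multiplicative ergodic theorem** [5, Theorem 2.10]. *Let $\vartheta$ be an invertible ergodic transformation of a Lebesgue space. Let $A(\omega)$ be a measurable family of compact operators on $H$, with $\log^+\|A\|\in L^1$ and top exponent $\lambda_1>-\infty$. Then there are $N\ge1$, $\lambda'<\lambda_1$ and a measurable splitting $H=U(\omega)\oplus F(\omega)$ into closed subspaces, with $\dim U=N$, such that*
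$$A(\omega)U(\omega)=U(\vartheta\omega),\qquad A(\omega)F(\omega)\subset F(\vartheta\omega).$$
*Nonzero vectors of $U$ have exponent $\lambda_1$, and vectors of $F$ have exponent less than $\lambda'$.*

**Ledrappier's theorem** [10], [18, Theorem 7.2]. *Let $\vartheta$ preserve the measure of a standard probability space, without being necessarily invertible. Let $Q(\omega)\in GL_N(\mathbb R)$ be a cocycle with $\log^+\|Q^{\pm1}\|\in L^1$ whose Lyapunov exponents all coincide. If a probability measure projects to the base measure and is invariant under $(\omega,[z])\mapsto(\vartheta\omega,[Q(\omega)z])$, then its conditional measures satisfy $Q(\omega)_*\mu_\omega=\mu_{\vartheta\omega}$ a.e.*

**Step 1: Existence of an invariant measure.** Proposition 2.1 and (1.2) give $\mathbb E\log\|S_T\|\ge-CT$, so $\lambda_1>-\infty$. The angular process is Feller, because $S_t$ is a bounded operator and $S_tu\neq0$ a.s. The sets $\{\Lambda\le R\}$ are compact in the unit sphere. The Krylov–Bogolyubov argument therefore yields an invariant measure for which $\Lambda$ is integrable. Let $\nu$ be its image in the projective space. By invariance and Theorem 4(a),
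$$\nu\ \text{gives zero mass to every closed hyperplane.}\tag{2.3}$$

**Step 2: The quotient cocycle.** Extend the noise to negative times, let $\vartheta$ be the time shift by one, and apply the multiplicative ergodic theorem to $A=S_1$. The space $F(\omega)$ consists of the vectors with exponent less than $\lambda_1$. It therefore depends only on the noise at positive times, and $F(\vartheta\omega)$ is independent of $S_1$. If $u\in F(\omega)$, then $S_1u\in F(\vartheta\omega)$. Theorem 4(a) and Fubini's theorem give
$$\mathbb P(u\in F(\omega))=0\quad\text{for every }u\ne0.\tag{2.4}$$

Let $P_\omega$ be the orthogonal projection onto $F(\omega)^\perp$. There is a linear map $Q(\omega):F(\omega)^\perp\to F(\vartheta\omega)^\perp$ with
$$P_{\vartheta\omega}S_1=Q(\omega)P_\omega,\qquad\|Q\|\le\|S_1\|.$$
In measurable orthonormal frames, $Q$ is an $N\times N$ matrix depending only on the noise at positive times. The isomorphism $P_\omega|_{U(\omega)}$ conjugates $S_1|_U$ to $Q$. Hence $Q$ is invertible, and the logarithms of the two determinants differ by a measurable coboundary.

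By Oseledets' theorem on $U$, we have $\frac1n\log|\det(S_n|_U)|\to N\lambda_1$. The contribution of the coboundary tends to zero in probability, so Birkhoff's theorem gives $\mathbb E\log|\det Q|=N\lambda_1$. Since $\|Q^{-1}\|\le\|Q\|^{N-1}/|\det Q|$, it follows that $\log^+\|Q^{-1}\|\in L^1$. The exponents of $Q$ are at most $\lambda_1$ and have sum $N\lambda_1$, so they all coincide.

**Step 3: $N=1$.** We work on the one-sided noise space. The measure $\mathbb P\otimes\nu$ is invariant under $(\omega,[u])\mapsto(\vartheta\omega,[S_1u])$. By (2.3), the measures $\mu_\omega=(P_\omega)_*\nu$ are well defined, and they are the conditional measures of an invariant measure for $Q$. Ledrappier's theorem gives $(P_{\vartheta\omega}S_1)_*\nu=(P_{\vartheta\omega})_*\nu$ a.s. By independence, for a.e. $\omega'$ the identity
$$(P_{\omega'}A)_*\nu=(P_{\omega'})_*\nu\tag{2.5}$$
holds for a set of $A$ of full measure, which is dense in $\Sigma_1$.

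By Theorem 3(b), $\Sigma_1$ contains an operator $A_*=\langle q,\cdot\rangle p$ with $p,q\ne0$. Using (2.4), fix such an $\omega'$ with $p\notin F(\omega')$, and let $A\to A_*$ in (2.5). By (2.3), $\langle q,u\rangle\ne0$ for $\nu$-a.e. $u$, and for those $u$ we have $[P_{\omega'}Au]\to[P_{\omega'}p]$. Thus $(P_{\omega'})_*\nu$ is the Dirac mass at $[P_{\omega'}p]$. This means that $\nu$ is carried by $\mathbb Rp+F(\omega')$, a closed subspace of codimension $N-1$. By (2.3), $N=1$.

**Step 4: Proof of (a) and (b).** The uniform boundedness principle gives $\|S_n|_F\|\le C(\omega)e^{\lambda'n}$. Since $F$ is a hyperplane, $\|{\wedge^2}S_n\|\le\|S_n\|\,\|S_n|_F\|$, and so $\lambda_2\le\lambda'<\lambda_1$. Let $e(\omega)$ span $U(\omega)$. Let $c_\omega$ be the continuous linear form with kernel $F(\omega)$ and $c_\omega(e)=1$. Then
$$S_nu_0=c_\omega(u_0)\,S_ne+O\big(e^{\lambda'n}\|u_0\|\big),\tag{2.6}$$
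and $c_\omega(u_0)\ne0$ a.s. by (2.4). This proves (a) along integer times.

Let now $n\le t\le n+1$. In (1.2) we have $\Lambda\ge0$ and all other coefficients are bounded. Hence a.s.
$$\log\|u(n+1)\|-o(n)\le\log\|u(t)\|\le\log\|u(n)\|+o(n).$$
Next, write $u(n)\wedge v(n)$ as a multiple of $w_1\wedge w_2$, where $w_1,w_2$ are orthonormal and measurable at time $n$. Since $\mathbb E\sup_{n\le t\le n+1}\|S_{n,t}w_i\|^2\le C$, the Borel–Cantelli lemma gives $\|u(t)\wedge v(t)\|\le e^{o(n)}\|u(n)\wedge v(n)\|$. This proves (a).

For $g$ Lipschitz, (a) implies $\mathcal P_tg(u_0)-\mathcal P_tg(v_0)\to0$. Integrating in $v_0$ against $\nu$, we get $\mathcal P_tg(u_0)\to\int g\,d\nu$. So $\nu$ is the only invariant measure, and it is ergodic. The formula for $\lambda_1$ follows from (1.2) and Birkhoff's theorem, applied to the process started from $\nu$.

**Step 5: Proof of (c).** Let $\nu_1$ be an ergodic measure of the angular process, and let $\bar\nu_1$ be its image under $\pi\mapsto-\pi$. By (b), $\frac12(\nu_1+\bar\nu_1)$ is the symmetric lift of $\nu$, whatever the choice of $\nu_1$. Hence $\nu_1$ and $\bar\nu_1$ are the only ergodic measures. If $m=a=1$, the measure of Step 1 built from $u_0=1$ is carried by the nonnegative functions, and the claim follows.

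It remains to show that $\nu_1\neq\bar\nu_1$ forces $m=a=1$. Choose an odd Lipschitz function $g$ with $\int g\,d\nu_1\ne0$. Draw $u_0$ and $v_0$ from $\nu_1$, independently of each other and of the noise. The time averages of $g$ along both angular processes converge to $\int g\,d\nu_1$.

By (2.6), (a) and the continuity of paths, the scalar product of the two angular processes tends to the sign of $c_\omega(u_0)c_\omega(v_0)$. If this sign were negative, the two averages would have opposite limits. So it is a.s. positive. Fixing a typical $\omega$, we obtain $\eta\ne0$ such that $\langle u,\eta\rangle>0$ for $\nu_1$-a.e. $u$.

By invariance, for $\nu_1$-a.e. $u$ we have $\langle S_1u,\eta\rangle>0$ a.s. Then $K_1(u)\ne H$, and Theorem 4(b) gives $m=a=1$. $\diamond$

## 3. Proof of Theorem 3

We first realize a large static control as a shift of the noise. The scaling $\phi/\tau$ is the one used in [4, Section 4.2].

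**Lemma 3.1.** *If $\phi\in\mathcal N$, then $e^\phi\,\Sigma_t\subset\Sigma_t$.*

**Proof.** Let $\phi=\sum_jc_jB_j$ and $0<\tau<t$. Add the drift $c_j/\tau$ to $W^j$ on $[t-\tau,t]$. This is a Cameron–Martin shift. It turns $S_t$ into $V_\tau S_{t-\tau}$, where $V_\tau$ is the solution operator on $[t-\tau,t]$ of
$$du=\big(-L+\phi/\tau\big)u\,dt+\sum_jB_ju\,dW^j .$$
By Girsanov's theorem, $V_\tau S_{t-\tau}\in\Sigma_t$ a.s.

For $s\le\tau$ we have $\|e^{s(-L+\phi/\tau)}\|\le e^{\|\phi\|_\infty}$. Duhamel's formula and Gronwall's lemma then give
$$\mathbb E\|V_\tau v-e^{\phi-\tau L}v\|^2\le C\tau\|v\|^2 .$$
We apply this to the columns of $S_{t-\tau}$, which is independent of $V_\tau$. As $\tau\to0$, the operators $e^{\phi-\tau L}$ converge strongly to $e^\phi$ by the Trotter–Kato theorem, and $S_{t-\tau}\to S_t$. Hence $V_\tau S_{t-\tau}\to e^\phi S_t$ in probability in $\mathcal L_2$.

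Since $\Sigma_t$ is closed, $e^\phi S_t\in\Sigma_t$ a.s. The lemma follows by continuity of $A\mapsto e^\phi A$. $\diamond$

Let $\Phi_n(x)=c_n\exp\big(n\sum_i\cos x_i\big)$, with $c_n$ chosen so that $\int\Phi_n=1$. These functions form an approximate identity. By (A.2), every translate $\Phi_n(\cdot-y)I$ has the form $e^\phi$ with $\phi\in\mathcal N$.

**Proof of (a).** The bounded operators that preserve $K_t(u)$ form a convex cone, closed under products and strong limits. By Lemma 3.1, this cone contains the translates of $\Phi_n$. It therefore contains $\psi*\Phi_n$ and, in the limit, $\psi$.

It also contains the exponentials of constant matrices, hence all matrices of positive determinant, hence all singular matrices. If $m\ge2$, every matrix is a sum of singular ones. $\diamond$

**Proof of (b).** Let $J=\operatorname{diag}(1,0,\dots,0)=\lim_ne^{n(J-I)}$. Since
$$\mathbb E\big[S_{t/2,t}\,J\,S_{t/2}\big]=e^{-tL/2}Je^{-tL/2}\ne0,$$
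there are $A,A'\in\Sigma_{t/2}$ with $A'JA\ne0$.

Both operators are Hilbert–Schmidt, so they have kernels. Thus there are $p,q\in L^2(\mathbb T^d;H)$ such that the first component of $Av$ is $\langle q(x),v\rangle$, and $A'(f,0,\dots,0)=\int f(x)p(x)\,dx$. Put $R(x)=\langle q(x),\cdot\rangle\,p(x)$. Then $R\in L^1(\mathbb T^d;\mathcal L_2)$ and $\int R=A'JA\ne0$.

By Lemma 3.1 and (2.1),
$$(\Phi_n*R)(y)=A'\,\Phi_n(\cdot-y)\,JA\in\Sigma_t\qquad\text{for all }y.$$
A subsequence of $\Phi_n*R$ converges to $R$ almost everywhere. Hence $R(y)\in\Sigma_t$ for a.e. $y$, and $R(y)$ has rank one on a set of positive measure. $\diamond$

## 4. Proof of Theorem 4

Call $\eta\in H$ *polar* if $\langle w,\eta\rangle\le0$ for all $w\in K_t(u)$. Equivalently, $\langle S_tu,\eta\rangle\le0$ a.s. By the Hahn–Banach theorem, $K_t(u)=H$ exactly when $0$ is the only polar vector. By Theorem 3(a), a polar vector satisfies
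$$w(x)\cdot\eta(x)\le0\ \text{ a.e., for every }w\in K_t(u).\tag{4.1}$$
This carries no information on the zero set of $w$, and we use pure diffusion to remove that set. The function $v=e^{-tL}u$ belongs to $K_t(u)$ by (2.2). It is real analytic and not identically zero, so $v(x)\ne0$ a.e.

**Step 1: Systems.** Let $m\ge2$. Apply (4.1) to $w=\pm Ev$, with $E$ an elementary matrix. This gives $v_i\eta_l=0$ a.e. for all $i,l$. Hence $\eta=0$.

**Step 2: The scalar heat equation.** Let $m=a=1$, and suppose that $u$ changes sign. For small $s\in(0,t)$, so does $w=e^{-sL}u$. By Theorem 3(a), the cone $K_s(u)$ contains $w^+$ and $-w^-$. By (2.2), $K_t(u)$ contains $e^{-(t-s)L}w^+$, which is strictly positive, and $-e^{-(t-s)L}w^-$, which is strictly negative. Then (4.1) gives $\eta=0$.

**Step 3: Creation of sign changes.** Let $m=1$ and $a>1$. We prepare a datum whose zeros split under pure diffusion. For $\varphi(x)=(1-\cos x_1)^2$ we have
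$$(e^{-\tau L}\varphi)(0)=\tfrac32-2e^{-\kappa_1\tau}+\tfrac12e^{-4^a\kappa_1\tau}=\kappa_1\tau\big(2-\tfrac124^a\big)+O(\tau^2).$$
Fix $\tau>0$ so small that this number is negative. Put
$$g=e^{-\tau L}\varphi,\qquad\chi=\mathbf 1_{\{g<0\}},\qquad c=-\int\chi g>0 .$$

Let $w=e^{-tL/2}u$ and $\tau_n=\tau n^{-2a}$. We apply a static control, then pure diffusion, then a second static control. By Theorem 3(a) and (2.2),
$$w_n=\chi(n\,\cdot)\;e^{-\tau_nL}\big[\varphi(n\,\cdot)\,w\big]\in K_{t/2+\tau_n}(u).$$
We have
$$e^{-\tau_nL}[\varphi(n\,\cdot)w]-g(n\,\cdot)w\to0\quad\text{in }H.$$
Indeed, for a single Fourier mode $w=e^{i\xi\cdot x}$ this follows from $\tau_n|n\zeta+\xi|^{2a}\to\tau|\zeta|^{2a}$, and the operators involved are uniformly bounded.

The functions $(\chi g)(n\,\cdot)$ converge weakly-$*$ to $-c$. Hence $w_n\rightharpoonup-cw$. Applying $e^{-(t/2-\tau_n)L}$, we find that $-cv$ is a limit of elements of $K_t(u)$. So both $v$ and $-v$ lie in $K_t(u)$, and (4.1) gives $\eta=0$. This completes the proof of (b).

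**Step 4: Proof of (a).** Let $Z=\langle S_tu,\eta\rangle$. If $Z=0$ a.s., then both $\eta$ and $-\eta$ are polar. For $m\ge2$, Step 1 gives $\eta=0$. For $m=1$, (4.1) gives $v\eta=0$ a.e., and again $\eta=0$. So $\mathbb P(Z=0)<1$.

We conclude by the classical zero-one law for analytic Gaussian functionals, see [3], whose proof is short here. Let $(G_i)$ be an orthonormal basis of the first Wiener chaos, and fix $i$. Write $Z=\sum_nb_nh_n(G_i)$, where the $h_n$ are the normalized Hermite polynomials and the $b_n$ depend only on the other coordinates.

Lemma 1.1 implies $\sum_n2^n\mathbb Eb_n^2<\infty$. By Mehler's formula, $\sum_n2^{-n}|h_n(z)|^2$ is locally bounded on $\mathbb C$. Hence, for a.e. value of the other coordinates, $Z$ is an entire function of $G_i$. It then vanishes either identically or on a null set.

Thus, up to null sets, $\mathbf 1_{\{Z=0\}}$ does not depend on $G_i$. This holds for every $i$, so all its nonconstant Hermite coefficients vanish. Therefore $\mathbb P(Z=0)\in\{0,1\}$, and (a) follows. $\diamond$

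## 5. Proof of Proposition 2.1

For $q\ge0$, let $\Pi_q$ be the spectral projection of $L$ on $[0,q]$. Set
$$y_q=\|\Pi_q\pi\|^2,\qquad r_q=\sum_j\|\Pi_qB_j\pi\|^2,\qquad M=\min\{q:\ y_q\ge\tfrac12\},\qquad\theta=1-\tfrac1{2a}\ge\tfrac12 .$$
The number $M$ is the energy median. The path $\pi_t$ is continuous in $H$, so $M$ is bounded on bounded time intervals. Hence the stopping times $T_n=\inf\{t:\int_0^t(\Lambda+M^{2\theta})\,ds\ge n\}$ tend to infinity.

**Step 1: The noise acts below the median.** There are $c,M_0>0$ such that
$$r_q\ge c\qquad\text{if }M\ge M_0\text{ and }q\ge M-cM^\theta.\tag{5.1}$$
To see this, let $\xi\in\mathbb Z^d\setminus\{0\}$. Moving its largest coordinate one unit towards zero gives a point $\xi'$ with $|\xi'|^2\le|\xi|^2-|\xi|/\sqrt d$. So, for large $M$, every Fourier mode with eigenvalue at most $M$ is sent by one of the multipliers $e^{\pm ix_l}$ to a mode with eigenvalue at most $M-cM^\theta$. Consequently
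$$\sum_{l,\pm}\|\Pi_qe^{\pm ix_l}\pi\|^2\ge y_M\ge\tfrac12 .$$
By (A.2) and the Cauchy–Schwarz inequality, the left side is at most $Cr_q$.

**Step 2: A bound for the median.** Fix $q\ge1$, and write $y=y_q$, $z=1-y$, $D=|q-\Lambda|$ and $\Theta=\Pi_q-y$. Itô's formula gives
$$dy=\Big[-2\langle\Theta\pi,L\pi\rangle+\sum_j\langle\Theta B_j\pi,B_j\pi\rangle-4\sum_j\langle\Theta\pi,B_j\pi\rangle\langle\pi,B_j\pi\rangle\Big]dt+2\sum_j\langle\Theta\pi,B_j\pi\rangle\,dW^j .$$
We have $\|\Theta\pi\|^2=yz$. If $\mu$ denotes the spectral measure of $L$ in the state $\pi$, then
$$-\langle\Theta\pi,L\pi\rangle=\int_{[0,q]}(\Lambda-\lambda)\,d\mu=\int_{(q,\infty)}(\lambda-\Lambda)\,d\mu\ge Dyz .$$
So the drift of $y$ is at least $2Dyz+r_q-C\sqrt y$, and its quadratic variation has rate at most $Cyz$.

Let $b\in(0,1]$ be a parameter, on which the constants $c,C$ below do not depend until it is fixed. Put
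$$\varepsilon=\frac1{bq^\theta},\qquad f_q(y)=-\int_y^1\frac{(1-s)^2}{s+\varepsilon}\,ds\le0 .$$
The drift of $f_q(y_q)$ is at least $g_q-\ell_q$, where
$$g_q=\frac{z^2(Dyz+r_q)}{y+\varepsilon},\qquad\ell_q=\frac{z^2}{y+\varepsilon}\Big(C\sqrt y+\frac{Cyz}{y+\varepsilon}-Dyz\Big)^+ .$$

We first estimate the loss $\ell_q$. If $q\ge M$, then $y\ge\frac12$, and $\ell_q$ vanishes unless $z\le C/D$. Hence $\ell_q\le C\min(1,D^{-2})$. If $q<M$, then $z>\frac12$ and $1/\varepsilon\le bM^\theta$. Using $C\sqrt y-Dy/4\le C'\min(1,D^{-1})$, we get
$$\ell_q\le CbM^\theta\Big(\min(1,D^{-1})+\mathbf 1_{\{D\le CbM^\theta\}}\Big).$$
Therefore
$$\int_1^\infty\ell_q\,dq\le C+CbM^\theta\log(2+M)+Cb^2M^{2\theta}.$$

We now estimate the gain $g_q$. Let $M$ be large. On the interval $[M-cM^\theta,M)$ we have $z>\frac12$, and (5.1) applies. On at least half of it we also have $D\ge cM^\theta/4$. There
$$g_q\ge c\,\frac{Dy+1}{y+\varepsilon}\ge c\min(D,1/\varepsilon)\ge c\,bM^\theta .$$
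Hence $\int_1^\infty g_q\,dq\ge c\,bM^{2\theta}$. Fixing $b$ small enough, we conclude that, for all values of $M$,
$$\int_1^\infty(g_q-\ell_q)\,dq\ge cM^{2\theta}-C .$$

Since $u_0$ is constant, $f_q(y_q)=0$ at time $0$. As $f_q\le0$, it follows that
$$\mathbb E\int_0^{T\wedge T_n}g_q\,dt\le\mathbb E\int_0^{T\wedge T_n}\ell_q\,dt .$$
We integrate in $q$. The right side stays finite by the definition of $T_n$. Letting $n\to\infty$ and using $2\theta\ge1$, we obtain
$$\mathbb E\int_0^TM\,dt\le CT.\tag{5.2}$$

**Step 3: From the median to the mean.** Let $w(\lambda)=(1+\lambda)^{-1/a}$. Then $\langle w(L)u,u\rangle\asymp\|u\|_{-1}^2$, and by (A.1) we have $\sum_j\|B_ju\|_{-1}^2\le C\|u\|_{-1}^2$. We use (1.2) for both norms. The process $\log\langle w(L)\pi,\pi\rangle$ is nonpositive, starts at zero, and has drift at least
$$2(\Lambda-\Lambda_w)-C,\qquad\text{where }\Lambda_w=\frac{\int\lambda w\,d\mu}{\int w\,d\mu}.$$
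We have $\int w\,d\mu\ge w(M)/2$. Moreover $w(\lambda)\le w(M)/4$ when $1+\lambda\ge4^a(1+M)$. Hence $\Lambda_w\le\Lambda/2+4^a(1+M)$, and the drift is at least $\Lambda-C(1+M)$. Stopping at $T_n$, taking expectations and using (5.2), we obtain the proposition. $\diamond$

## 6. Proof of Theorem 2

### 6.1. Preliminary estimates

The main point is a bound on negative moments that is uniform in the initial state. Itô's formula in a negative Sobolev norm has been used to bound from below the decay of passive scalars [2]. Here it needs a correcting term.

**Lemma 6.1.** *There are $\alpha\in(0,1]$ and $C>0$ such that, for all nonzero $u_0\in H$,*
$$\mathbb E\|u(t)\|_*^{-2\alpha}\le Ce^{Ct}\|u_0\|_*^{-2\alpha},\qquad\mathbb E\|u(t)\|_*^2\le Ce^{Ct}\|u_0\|_*^2\qquad(t\ge0),\tag{6.1}$$
$$\mathbb E\|u(t)\|^2\le C\|u_0\|_*^2\qquad(\tfrac12\le t\le2).\tag{6.2}$$

**Proof. Step 1: Low and high frequencies.** By (A.3),
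$$\sum_j|\widehat{B_ju}(\zeta)|^2\asymp\sum_\xi\langle\xi-\zeta\rangle^{-2\gamma}|\hat u(\xi)|^2 .$$
For $0\le s\le\gamma$, splitting the sum at $|\zeta|=|\xi|/2$ gives $\sum_\zeta\langle\zeta\rangle^{-2s}\langle\xi-\zeta\rangle^{-2\gamma}\le C\langle\xi\rangle^{-2s}$. Hence
$$\sum_j\|B_ju\|_{-s}^2\le C\|u\|_{-s}^2\qquad(0\le s\le\gamma).\tag{6.3}$$

Let $\Pi$ be the projection on the frequencies $|\xi|\le R$, and set
$$l=\|\Pi u\|_*^2,\qquad h=\|(1-\Pi)u\|_*^2,\qquad Y=\|u\|_{-\gamma}^2 .$$
The mode $\zeta=0$ and (6.3) with $s=\gamma$ give
$$r:=\sum_j\|\Pi B_ju\|_*^2\asymp Y,\qquad r':=\sum_j\|(1-\Pi)B_ju\|_*^2\le\varepsilon Y,\qquad\varepsilon=CR^{-2a}.$$
For large $R$ we also have
$$\Gamma:=2\langle L(1-\Pi)u,u\rangle_*+\|\Pi u\|_{-\gamma}^2-r'\asymp Y .$$
All these constants are independent of $R$.

By Itô's formula, $l$ has drift $r+O_R(l)$ and $h$ has drift $-\Gamma+O_R(l)$. Their quadratic variations have rates at most $4lr$ and $4\varepsilon hY$.

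**Step 2: A corrected negative power.** Fix $A\ge1$, independent of $R$, so large that
$$24r/A\le\Gamma/2,\qquad A\Gamma\ge r+Y .$$
Take $R$ so large that $A\varepsilon\le1$. Put
$$X=l+Ah,\qquad\varrho=Ah/X\in[0,1],\qquad G=X^{-\alpha}+hX^{-1-\alpha}.$$
Then $X\asymp\|u\|_*^2$ and $X^{-\alpha}\le G\le2X^{-\alpha}$. The quadratic variation of $X$ has rate
$$V\le8X\big((1-\varrho)r+A\varepsilon Y\big)\le CXY .$$
The covariation of $h$ and $X$ has rate $V'$ with $|V'|\le C\sqrt\varepsilon\,XY$.

Let $p=1+\alpha\le2$. The drift of $X^{-\alpha}$ is at most $X^{-p}\big(C\alpha AY+O_R(X)\big)$. The drift of $hX^{-p}$ equals $X^{-p}$ times
$$-\Gamma-\frac{p\varrho}A(r-A\Gamma)+\frac{p(p+1)}2\,\frac{\varrho V}{AX}-p\frac{V'}X+O_R(X).$$
This expression is at most
$$-(1-\varrho)\Big(\Gamma-\frac{24r}A\Big)-\frac{\varrho r}A+C(\alpha+\sqrt\varepsilon)Y+O_R(X).$$
The first two terms add up to at most $-cY/A$. We now fix $R$ large and $\alpha$ small, so that this absorbs all the other terms containing $Y$. The drift of $G$ is then at most $CG$. So $e^{-Ct}G$ is a nonnegative local supermartingale, which proves the first bound in (6.1).

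**Step 3: Smoothing.** The drift of $X$ is at most $-Y+CX$. This gives the second bound in (6.1), together with
$$\mathbb E\int_0^2\|u\|_{-\gamma}^2\,dt\le C\|u_0\|_*^2 .$$
By (6.3), for $0\le s\le\gamma$ and $0\le t_0\le t\le2$,
$$\mathbb E\|u(t)\|_{-s}^2+\mathbb E\int_{t_0}^t\|u\|_{H^{a-s}}^2\,dt'\le C\,\mathbb E\|u(t_0)\|_{-s}^2 .$$
Each use of this inequality gains $a$ derivatives, at a suitable time in any given short interval. Finitely many uses give (6.2). $\diamond$

**Lemma 6.2.** *For every $\epsilon>0$ and all sufficiently small $\beta>0$ there is $C$ such that*
$$\mathbb E\|u(t)\|_*^{-\beta}\le Ce^{-\beta(\lambda_1-\epsilon)t}\|u_0\|_*^{-\beta}\qquad\text{for all }t\ge0,\ u_0\in H\setminus\{0\}.$$

**Proof.** Let $\|u_0\|_*=1$ and $Z_n=\log\|S_nu_0\|_*$. All estimates below are uniform in $u_0$.

The laws of $S_1u_0$ are tight in $H\setminus\{0\}$. Indeed, $S_{1/2}u_0$ is bounded in probability by (6.2), the operator $S_{1/2,1}$ is compact, and $\|S_1u_0\|$ is bounded below in probability by (6.1).

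If $v_n\to v\ne0$ in $H$, then (2.4) and (2.6) give $\frac1n\log\|S_nv_n\|\to\lambda_1$ a.s. Hence $\frac1n\log\|S_nv\|\to\lambda_1$ in probability, uniformly for $v$ in compact subsets of $H\setminus\{0\}$. By tightness and the Markov property, $\frac1n\log\|S_{n+1}u_0\|\to\lambda_1$ in probability, uniformly in $u_0$.

By (6.2), $\mathbb E\big[\|S_{n+1}u_0\|^2e^{-2Z_n}\big]\le C$. It follows that
$$\sup_{u_0}\mathbb P\big(Z_n/n<\lambda_1-\epsilon'\big)\to0\qquad\text{for every }\epsilon'>0 .$$
By (6.1) and Jensen's inequality, $\mathbb Ee^{2\alpha|Z_n|/n}\le C$, so the variables $Z_n/n$ are uniformly integrable. We can therefore fix $n$ such that $\mathbb EZ_n\ge(\lambda_1-\epsilon/2)n$ for all $u_0$.

For this $n$ and small $\beta$, Taylor's formula and (6.1) give
$$\mathbb Ee^{-\beta Z_n}\le1-\beta\,\mathbb EZ_n+C_n\beta^2\le e^{-\beta(\lambda_1-\epsilon)n}.$$
We iterate this inequality by the Markov property, and use (6.1) on the remaining time interval. $\diamond$

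### 6.2. Proof of Theorem 2 completed

By Theorem 1(a), there is $\epsilon>0$ with $\lambda_2<\lambda_1-3\epsilon$. Choose $n_0$ such that $\mathbb E\log\|{\wedge^2}S_{n_0}\|<(2\lambda_1-3\epsilon)n_0$. As $\beta\downarrow0$,
$$\beta^{-1}\log\mathbb E\|{\wedge^2}S_{n_0}\|^\beta\to\mathbb E\log\|{\wedge^2}S_{n_0}\| .$$
By submultiplicativity and independence, for all small $\beta$,
$$\mathbb E\|{\wedge^2}S_n\|^\beta\le Ce^{\beta(2\lambda_1-3\epsilon)n}\qquad(n\ge0).\tag{6.4}$$

Let $\|u_0\|_*=\|v_0\|_*=1$, and write $v_0=cu_0+\delta_*(u_0,v_0)\,w$ with $w\in H$ and $\|w\|_*=1$. Let $t=t_0+n$, with $t_0\in[1,2)$ and $n$ a nonnegative integer. Since $\|\cdot\|_*\le\|\cdot\|$, both $\delta(u(t),v(t))$ and $\delta_*(u(t),v(t))$ are at most
$$\delta_*(u_0,v_0)\,\frac{\|{\wedge^2}S_{t_0,t}\|\ \|S_{t_0}u_0\|\ \|S_{t_0}w\|}{\|u(t)\|_*\,\|v(t)\|_*}.$$
We raise this to the power $\beta$ and apply Hölder's inequality to the five random factors. If $\beta$ is small, we may use (6.2), as well as (6.4) and Lemma 6.2 with exponent $5\beta$. The expectation is then at most
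$$C\,\delta_*(u_0,v_0)^\beta\,e^{\beta(2\lambda_1-3\epsilon)t}\,e^{-2\beta(\lambda_1-\epsilon)t}=Ce^{-\beta\epsilon t}\,\delta_*(u_0,v_0)^\beta .$$
This proves the theorem with $\rho=\beta\epsilon$. $\diamond$
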